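# A short proof of local well-posedness for capillary water waves with moving contact points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ming and Wang proved that two-dimensional capillary-gravity water waves with moving contact points are locally well-posed when both contact angles are acute. We give a short proof based on one energy inequality and one Schauder estimate. The proof works for all contact angles in $(0,\pi)$. For acute angles it recovers the Sobolev regularity of Ming and Wang, with fewer compatibility conditions.

## 1. Introduction

An ideal fluid fills a bounded planar domain $\Omega_t$. Its boundary consists of a free surface $\Gamma_t$ and an arc of a fixed smooth curve $B$, meeting at two contact points with interior angles $\omega_0,\omega_1$. Write $q=(q_1,q_2)$ for points, $n$ for the outer normal, $\tau$ for the unit tangent, and $\kappa=\partial_\tau n\cdot\tau$. The equations are

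$$
\begin{cases}
v_t+v\cdot\nabla v=-\nabla(P+gq_2),\quad \operatorname{div}v=\operatorname{curl}v=0&\text{in }\Omega_t,\\
v\cdot n=\text{normal velocity of }\Gamma_t,\quad P=\sigma\kappa&\text{on }\Gamma_t,\\
v\cdot n=0&\text{on }B,\\
\beta v_i=\sigma(\cos\omega_s-\cos\omega_i),&i=0,1.
\end{cases}\tag{WW}
$$

Here $\sigma>0$, $\beta\ge0$, $\omega_s$ is the static angle, and $v_i$ is the velocity of the contact point along $B$ towards the dry side. The last line is the contact law of Ren and E [13].

**Previous results.** For $\beta>0$ and a bottom that is straight near the contact points, Ming and Wang proved local well-posedness for angles below $\pi/16$ [11], and then for angles below $\pi/2$ [12]. Their proof uses an evolution equation for the gradient of a modified curvature, singular decompositions at the corners, two levels of corrected energy estimates, and an iteration for an enlarged system. Huang, Li and Wang [7] extended this approach to compressible fluids, again for acute angles. I know of no simpler proof of the theorem of [12], and of no result for obtuse angles.

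**What is new.** Theorem A gives existence, uniqueness and continuous dependence for all angles in $(0,\pi)$. Theorem B specializes it to acute angles and contains the main theorem of [12], as explained in §5.3.

The proof writes (WW) as $J\dot U+\mathcal H'(U)=0$, where $\mathcal H$ is the physical energy and $J$ is a constant operator with $\langle JZ,Z\rangle\ge0$. Each time derivative $Z$ of $U$ solves an equation $J\dot Z+\mathcal H''(U)Z=F$. Pairing with $\dot Z$ estimates $Z$ in $H^1$. Since $\mathcal H$ involves only first derivatives, this requires only $C^1$ bounds on $U$ and $\dot U$. The Neumann problem supplies these in every convex corner. No bound on $\nabla v$, singular expansion or Dirichlet–Neumann operator is needed.

Two elliptic results are quoted: the classical Schauder estimate away from corners and, for Theorem B only, Sobolev regularity of the Neumann Laplacian on a polygon.

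**Sources of ideas.** The variational structure is due to Luke [10] and Zakharov [16], and Beyer and Günther [1] used such a structure for capillary drops. Differentiating in time and recovering spatial regularity elliptically is classical [2, 8], and is used for contact points in [6, 12]. Shatah and Zeng [14] also derive well-posedness of capillary waves from an abstract theorem. Lemma 4 adapts Friedrichs' argument [4]. Lemma 5 uses Campanato's iteration; for related corner estimates see [9].

## 2. Formulation and results

### 2.1 Coordinates

Fix a reference fluid domain $\Omega$, normally the initial one, with free surface $\Gamma$ and contact points $p_0,p_1$. It is a Jordan domain, and $\Gamma$ need not be a graph. Fix $0<\alpha<1/2$ such that $\Gamma\in C^{1,\alpha}$ and both angles lie in $(0,\pi/(1+\alpha))$.

Let $d$ be the signed distance to $B$, positive on the fluid side. Choose a $C^1$ function $f$ near $\Gamma$ that has positive derivative along $\Gamma$, equals $d$ near $p_0$, and equals $1-d$ near $p_1$. Mollifying away from these points makes $f$ smooth.

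Let $\mu=\pm\nabla^\perp f$ point out of $\Omega$ along $\Gamma$, and let $\Psi_y$ be its flow. Near the contact points, $\mu$ restricts to a unit tangent of $B$. Parametrize $\Gamma$ by $\gamma:I=[0,1]\to\Gamma$ with $f(\gamma(x))=x$. Then
$$(x,y)\longmapsto\Psi_y(\gamma(x))$$
is an area-preserving $C^{1,\alpha}$ chart for small $|y|$. In this chart the fluid is $\{y<0\}$ and the bottom is $\{x=0,1\}$. We identify functions on $\Gamma$ with functions on $I$.

Take $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and a small $\delta>0$ to be fixed in Lemma 6. Put
$$E\eta=\chi(y/\delta)\eta(x),\qquad \Phi(q)=\Psi_{E\eta(q)}(q),\qquad z=\Phi\circ\gamma,$$
with $\Phi$ the identity outside the chart. For small $\eta$, the map $\Phi$ is a diffeomorphism from $\Omega$ onto the fluid domain with surface $\{y=\eta(x)\}$. On that surface $\mu\cdot n\,ds=dx$.

A hat denotes composition with $\Phi$. Let $\phi$ be the velocity potential composed with $\Phi$, and set
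$$\hat v=D\Phi^{-T}\nabla\phi,\qquad A=(\det D\Phi)\,D\Phi^{-1}D\Phi^{-T}.$$
After adding a function of time to $\phi$, Euler's equation is equivalent to Bernoulli's law
$$\hat P=-\phi_t+\hat v\cdot\Phi_t-\tfrac12|\hat v|^2-g\,\Phi\cdot e_2.\tag{1}$$
We take (1) as the definition of $P$. Then (WW) becomes the following system for $U=(\eta,\phi)$:
$$\int_\Omega A\nabla\phi\cdot\nabla\xi=\int_I\eta_t\,\xi\quad\text{for all }\xi\in H^1(\Omega),\tag{2a}$$
$$\hat P=\sigma\kappa\quad\text{on }\Gamma,\tag{2b}$$
$$\beta\eta_t(i)=\sigma(\cos\omega_s-\cos\omega_i),\quad i=0,1.\tag{2c}$$

### 2.2 The energy form

We use the spaces
$$X=H^1(I)\times H^1(\Omega),\qquad Y=C^{1,\alpha}(I)\times C^{1,\alpha}(\overline\Omega),$$
and write $C^jV$ for $C^j([0,T];V)$. Define
$$\mathcal H(U)=\int_{\Phi(\Omega)}\big(\tfrac12|v|^2+gq_2\big)+\sigma\int_I|z_x|-\sigma\cos\omega_s\,\big(\eta(0)+\eta(1)\big),$$
$$\langle J(u,\varphi),(h,\xi)\rangle=\int_I(\varphi h-u\xi)+\beta\sum_{i=0,1}u(i)h(i).$$

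**Lemma 1.** *For $U\in C^1Y$ with $\eta$ small, system (2) is equivalent to*
$$J\dot U+\mathcal H'(U)=0\quad\text{in }X^*.\tag{3}$$
*The free surface of such a solution is $C^2$.*

*Proof.* Testing (3) with $(0,\xi)$ gives (2a).

A variation $h\in C^1(I)$ of $\eta$ transports the domain and the potential along $w=((Eh)\circ\Phi^{-1})\mu$. This field is tangent to $B$, and $w\cdot n\,ds=h\,dx$ on the surface. The kinetic energy varies by
$$\int_{\Omega_t}\big(\tfrac12|v|^2\,\mathrm{Id}-v\otimes v\big):Dw.$$
Under (2a), the tensor is divergence free and continuous up to the boundary. The integral therefore equals $\int_I(\frac12|\hat v|^2-\eta_t\hat v\cdot\mu)h$. By (1), testing (3) with $(h,0)$ gives
$$\sigma\int_I\tau\cdot\partial_x\big(h\mu(z)\big)-\int_I\hat Ph+\sum_i\big(\beta\eta_t(i)-\sigma\cos\omega_s\big)h(i)=0.$$
This implies $\tau\cdot\mu(z)\in C^1$. Hence $\tau\in C^1$, because $\mu$ is transversal. The first integral is then $\int_I\kappa h+\sum_ih(i)\cos\omega_i$, so the identity is (2b) together with (2c). The steps are reversible. ∎

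We will also need this computation without assuming (2a). If $\hat v\in H^{3/2}$ and $\tau\in H^1$, write the integrand of the kinetic variation as $\operatorname{div}(\frac12|v|^2w)-v\cdot\nabla(v\cdot w)$. With $\xi'=\xi-\hat v\cdot\hat w$, this gives

$$
\begin{aligned}
\langle J\dot U+\mathcal H'(U),(h,\xi)\rangle={}&\int_\Omega A\nabla\phi\cdot\nabla\xi'-\int_I\eta_t\xi'+\int_I(\sigma\kappa-\hat P)h\\
&+\sum_i\big(\beta\eta_t(i)+\sigma\cos\omega_i-\sigma\cos\omega_s\big)h(i).
\end{aligned}\tag{4}
$$

### 2.3 Results

For $k\ge2$, a *compatible $k$-jet* is a tuple $(U_0,\dots,U_k)\in Y^k\times X$ such that
$$JU_{j+1}+\partial_t^j\mathcal H'(\Pi(t))\big|_{t=0}=0\quad(0\le j<k),\qquad \Pi(t)=\sum_{j<k}\frac{t^j}{j!}U_j.$$
These conditions hold for the initial derivatives of any solution in $C^{k-1}Y\cap C^kX$.

**Theorem A (all angles).** *Let $U_*=(0,\phi_*)\in Y$, and let $\delta$ be sufficiently small. There is $\rho>0$, and for every $R$ there is $T>0$, with the following property. Let $k\ge2$, and take a compatible $k$-jet with*
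$$\|U_0-U_*\|_Y\le\rho,\qquad \|U_1\|_Y+\|U_2\|_X\le R.$$

1. *Equation (3) has a solution $U\in C^{k-1}Y\cap C^kX$ with $\partial_t^jU(0)=U_j$ for $j<k$.*
2. *It is the only solution in $C^1Y$ with $U(0)=U_0$.*
3. *It depends continuously in $C^{k-1}Y\cap C^kX$ on the jet in $Y^k\times X$.*

There is no smallness assumption, since $\Omega$ and $\phi_*$ are arbitrary. The time $T$ does not depend on $k$.

For acute angles we state the result in terms of the pressure. It satisfies
$$-\Delta P=|\nabla v|^2\ \text{ in }\Omega_t,\qquad \partial_n(P+gq_2)=v\cdot\nabla_vn\ \text{ on }B.\tag{5}$$
Following [12], and keeping gravity in the bottom condition, let $P_{v,v}$ be the mean-zero solution of (5) whose normal derivative is constant along $\Gamma_t$. Consider the class
$$\eta\in C^{k-2}H^4\cap C^{k-1}H^{5/2},\qquad \hat P\in C^{k-2}H^{5/2}.\tag{$S_k$}$$

*Data of class $k$* are data whose initial time derivatives, computed from the equations, have the regularity $(S_k)$ and satisfy the contact law (2c) to order $k-1$. "Computed from the equations" means that the derivatives $\eta_j$ ($j\le k$) and $\phi_j\in H^2(\Omega)$ ($j<k$) satisfy (2a) to order $k-1$ and (2b) to order $k-2$ at $t=0$. We normalize $\int_\Omega\phi_0=0$ and measure data in the norms of $(S_k)$ at $t=0$.

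For $k=2$ the conditions are:

- $\Gamma_0\in H^4$ and $v_0\cdot n\in H^{5/2}(\Gamma_0)$;
- the solution $P_0$ of (5) with $P_0=\sigma\kappa$ on $\Gamma_0$ lies in $H^{5/2}$;
- the contact law and its first time derivative hold at $t=0$.

Indeed, (1) then defines $\phi_1$, and (5) gives the differentiated interior and bottom equations in (2a). The differentiated surface equation defines $\eta_2$.

**Theorem B (acute angles).** *Let $\Gamma\in H^4$ have both angles in $(0,\pi/2)$. Data of class $k\ge2$ on $\Omega$ generate a solution of (WW) on an interval $[0,T]$, unique in the class $(S_2)$. For some $\vartheta>0$,*

$$
\begin{aligned}
\eta&\in C^{k-2}H^4\cap C^{k-1}H^{5/2}\cap C^kH^1,\\
\hat v&\in C^{k-2}H^{2+\vartheta}\cap C^{k-1}H^{3/2}\cap C^kL^2,\\
\hat P&\in C^{k-3}H^3\cap C^{k-2}H^{5/2}\cap C^{k-1}H^1,\\
\hat P_{v,v}&\in C^{k-2}H^3\cap C^{k-1}H^{5/2},
\end{aligned}\tag{6}
$$

*where $C^{k-3}H^3$ is omitted if $k=2$. Nearby data of class $k$ have solutions on the same interval, and these depend continuously on the data in all the norms (6).*

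## 3. An abstract existence theorem

In this section $X$ is a real Hilbert space with norm $|\cdot|$, and $Y$ is a compactly embedded Banach space with norm $\|\cdot\|$. We study
$$K\dot U+N(U)=0$$
near $U_*\in Y$ under three assumptions.

- **(A1)** $K:X\to Y$ is bounded and linear, and $(KZ,Z)\ge0$.
- **(A2)** $N$ is a smooth map from a ball about $U_*$ in $Y$ into $Y$. Its derivative $N'(U)$ is the restriction of a self-adjoint operator $S(U)\in\mathcal L(X)$, which depends smoothly on $U$. Each derivative of $N$ and $S$ is bounded on the ball.
- **(A3)** $S(U_*)=\mathrm{Id}-Q$, where $Q:X\to Y$ is bounded and vanishes on $\ker K$.

**Proposition 2.** *Under (A1)–(A3), the conclusions of Theorem A hold with $K,N$ in place of $J,\mathcal H'$.*

Choose a ball $\mathcal O=\{\|U-U_*\|<2\rho\}$ on which $S(U)-S(U_*)$ has norm at most $1/4$ in both $\mathcal L(X)$ and $\mathcal L(Y)$. Throughout, $T\le1$ and $K_\varepsilon=K+\varepsilon\,\mathrm{Id}$.

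For some $\nu>0$ we have $(QZ,Z)\le\frac18|Z|^2+\frac\nu2|KZ|^2$. Otherwise there would be unit vectors $Z_m\rightharpoonup Z$ with $KZ_m\to0$ and $(QZ_m,Z_m)>1/8$. But compactness gives $QZ_m\to QZ=0$.

Consequently, for every self-adjoint $S$ within $1/4$ of $S(U_*)$ and all small $\varepsilon\ge0$,
$$(SZ,Z)+\nu|K_\varepsilon Z|^2\ge\tfrac12|Z|^2.\tag{7}$$

The identity $N^{(m)}(U)[Z_1,\dots,Z_m]=S^{(m-1)}(U)[Z_2,\dots,Z_m]Z_1$ gives
$$|N^{(m)}(U)[Z_1,\dots,Z_m]|\le C_m|Z_1|\,\|Z_2\|\cdots\|Z_m\|.\tag{8}$$
By symmetry, any one argument may be the one measured in $X$.

### 3.1 The linear equation

Let $S(t)$ be self-adjoint, within $1/4$ of $S(U_*)$, and of class $W^{1,\infty}(0,T;\mathcal L(X))$. For $F\in W^{1,1}(0,T;X)$ put $[F]_t=|F(0)|+\int_0^t|\dot F|$.

**Lemma 3.** *If $Z$ is Lipschitz in $X$ and $K_\varepsilon\dot Z+SZ=F$, then, uniformly for small $\varepsilon\ge0$,*
$$|Z(t)|\le Ce^{C\int_0^t|\dot S|}\big(|Z(0)|+[F]_t\big).\tag{9}$$

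*Proof.* Let
$$e=(SZ,Z)-2(F,Z)+\nu|K_\varepsilon Z|^2+5|F|^2.$$
By (7), $e$ is comparable to $|Z|^2+|F|^2$. The equation gives
$$\dot e=-2(K_\varepsilon\dot Z,\dot Z)+(\dot SZ,Z)-2(\dot F,Z)+2\nu(K_\varepsilon Z,F-SZ)+10(F,\dot F).$$
The first term is nonpositive, so $\dot e\le C(1+|\dot S|)e+C|\dot F|\sqrt e$. Apply Gronwall's lemma. ∎

**Lemma 4.** *Suppose that $Z\in L^\infty(0,T;X)$, $Z_0\in X$, and*
$$KZ(t)=KZ_0+\int_0^t(F-SZ)\quad\text{for a.e. }t.$$
*Then $Z\in C^0X$, and (9) holds with $|Z_0|$ in place of $|Z(0)|$. Moreover, $Z$ is a uniform limit of Lipschitz functions $Z^m$ with $[K\dot Z^m+SZ^m-F]_T\to0$.*

*Proof.* By (7), $S(0)$ is coercive on $\ker K$. Using Lax–Milgram, add to $Z_0$ an element of $\ker K$, of norm at most $C(|Z_0|+|F(0)|)$, so that $F(0)-S(0)Z_0\perp\ker K$.

Since $K+K^*\ge0$, we have $\ker K=\ker K^*$. Thus $(\ker K)^\perp$ is the closure of the range of $K$. Given $\theta>0$, we can therefore choose $Z_1$ with
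$$|KZ_1+S(0)Z_0-F(0)|<\theta.$$
For $t<0$ set $S=S(0)$, $Z=Z_0+tZ_1$ and $F=KZ_1+SZ$. Then $(KZ)^{\cdot}+SZ=F$ holds across $t=0$, and $F$ has a jump of size less than $\theta$ there.

Write $Z_h(t)=h^{-1}\int_{t-h}^tZ$, and similarly for other functions. Then
$$K\dot Z_h+SZ_h=F_h+r_h,\qquad r_h=SZ_h-(SZ)_h.$$
Here $r_h(0)=0$ and
$$\dot r_h(t)=\dot S(t)Z_h(t)-\frac{S(t)-S(t-h)}h\,Z(t-h)\longrightarrow0\quad\text{in }L^1(0,T;X).$$
Also $\limsup_{h\to0}[F_h-F]_T\le2\theta$, $Z_h(0)\to Z_0$, and $Z_h\to Z$ in $L^1$.

Choose a diagonal sequence with $\theta,h\to0$. By Lemma 3 it is Cauchy in $C^0X$, and (9) passes to the limit. ∎

### 3.2 Proof of Proposition 2

**Step 1: an ordinary differential equation.** For $\varepsilon>0$, the operator $K_\varepsilon$ is invertible on $X$ by Lax–Milgram. It is also invertible on $Y$, since $\varepsilon Z=K_\varepsilon Z-KZ$. Hence
$$K_\varepsilon\dot U+N(U)=\varepsilon\dot\Pi,\qquad U(0)=U_0\tag{10}$$
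has a smooth local solution in $Y$. Take $\varepsilon$ so small that all derivatives of $\varepsilon\Pi$ have $Y$-norm at most $1$ on $[0,1]$.

Write $\partial_t^jN(U)=S(U)U^{(j)}+R_j$. Here $R_1=0$, and $R_j$ is a sum of terms
$$N^{(m)}(U)[U^{(i_1)},\dots,U^{(i_m)}],\qquad m\ge2,\quad i_l\ge1,\quad \textstyle\sum i_l=j.$$
Differentiating (10) gives
$$K_\varepsilon U^{(j+1)}+S(U)U^{(j)}=F_j:=\varepsilon\Pi^{(j+1)}-R_j.\tag{11}$$
By compatibility and induction, $U^{(j)}(0)=U_j$ for $j<k$, while $W=U^{(k)}(0)$ satisfies $K(W-U_k)+\varepsilon W=0$. Pairing with $W-U_k$ shows that $|W|\le|U_k|$.

**Step 2: uniform bounds.** For $1\le j<k$ and $V=U^{(j)}$, rewrite (11) as
$$\varepsilon\dot V+V=(S(U_*)-S(U))V+QV-K\dot V+F_j.$$
Solve for $V$ with the kernel $\varepsilon^{-1}e^{-t/\varepsilon}$, which has integral one. The first term on the right is absorbed, and $Q,K$ map $X$ to $Y$. Since $|V(t)|\le|U_j|+\sup_{[0,t]}|\dot V|$, we obtain
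$$\sup_{[0,t]}\|U^{(j)}\|\le C\Big(\|U_j\|+\sup_{[0,t]}|U^{(j+1)}|+\sup_{[0,t]}\|F_j\|\Big).\tag{12}$$

Let $M(t)=1+R+\sup_{[0,t]}|\ddot U|$. Then (12) gives $\|\dot U\|\le CM$. Since $R_2=N''(U)[\dot U,\dot U]$, (8) gives $|\dot F_2|\le CM^3$. Lemma 3, applied to (11) with $j=2$, yields
$$M(t)\le C_0e^{C_0tM(t)}\big((1+R)^2+tM(t)^3\big).$$
By continuity there is $T=T(R)>0$ such that $M\le4C_0(1+R)^2$ and $\|U-U_0\|\le\rho/2$ up to time $T$. In particular, the solution of (10) exists on $[0,T]$.

For $3\le j\le k$, suppose inductively that $U$ is bounded in $C^{j-2}Y\cap C^{j-1}X$. Then $F_{j-1}$ is bounded in $Y$, so (12) gives
$$\|U^{(j-1)}(t)\|\le C\Big(1+\sup_{[0,t]}|U^{(j)}|\Big).$$
In each term of $\dot R_j$, measure the highest derivative in $X$. If it has order $j$, the only other argument is $\dot U$. Otherwise it is already bounded, and at most one other argument has order $j-1$. Hence $|\dot F_j(t)|\le C(1+\sup_{[0,t]}|U^{(j)}|)$.

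Lemma 3 and Gronwall's lemma close the induction. The solutions $U^\varepsilon$ of (10) are thus bounded in $C^{k-1}Y\cap C^kX$ in terms of the norm of the jet.

**Step 3: uniqueness and convergence.** For two curves $U,\widetilde U$ in $\mathcal O$,
$$N(U)-N(\widetilde U)=\bar S\,(U-\widetilde U),\qquad \bar S=\int_0^1S\big(sU+(1-s)\widetilde U\big)\,ds.\tag{13}$$
If both curves lie in $C^1Y$, Lemma 3 applies with coefficient $\bar S$. This proves uniqueness in $\mathcal O$. By continuation, any other solution agrees with one that stays in $\mathcal O$.

By Step 2, $[K\dot U^\varepsilon+N(U^\varepsilon)]_T=O(\varepsilon)$. So (13) and Lemma 3 also show that $U^\varepsilon$ is Cauchy in $C^0X$. By interpolation in time, it converges in $C^{k-1}X$ to some $U\in W^{k,\infty}(0,T;X)$.

The derivative of $N+Q$ is within $1/4$ of the identity on $\mathcal O$. Thus $N+Q$ has a smooth Lipschitz inverse $\Theta$ on its open image, with bounded derivatives. The identity
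$$(N+Q)(U^\varepsilon)=QU^\varepsilon-K\dot U^\varepsilon+\varepsilon(\dot\Pi-\dot U^\varepsilon)$$
shows that $U^\varepsilon\to U$ in $C^0Y$. Hence $U$ stays in $\mathcal O$ and solves the equation, and
$$U=\Theta(QU-K\dot U).\tag{14}$$
In particular, $U\in W^{k-1,\infty}(0,T;Y)$.

**Step 4: continuity in time.** The arguments of $R_k$ are bounded in $Y$ and Lipschitz in $X$. By (8), $F=-R_k$ is Lipschitz in $X$. Differentiating the equation shows that $Z=U^{(k)}$ satisfies the hypothesis of Lemma 4 with $S=S(U)$ and $Z_0=U_k$. Therefore $U\in C^kX$, and (14) gives $U\in C^{k-1}Y$.

**Step 5: continuous dependence.** Let a sequence of jets converge, with solutions $U^n$, and let $U$ be the solution for the limit jet. Define $Z^n,S^n,F^n$ as in Step 4. Below, $o(1)$ is uniform in $t$.

As in Step 3, $U^n\to U$ in $C^{k-1}X$. By (14), $U^n\to U$ in $C^{k-2}Y$ and
$$\|\partial_t^{k-1}(U^n-U)\|\le C|Z^n-Z|+o(1).$$
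With (8), this gives
$$|S^n-S|+|F^n(0)-F(0)|=o(1),\qquad |\dot S^n-\dot S|+|\dot F^n-\dot F|\le C|Z^n-Z|+o(1).$$

Fix $\theta\in(0,1)$. Lemma 4 provides a Lipschitz $\widetilde Z$ such that $\widetilde F=K\dot{\widetilde Z}+S\widetilde Z$ satisfies $\sup|\widetilde Z-Z|+[\widetilde F-F]_T\le\theta$. Apply Lemma 4 to $Z^n-\widetilde Z$ with coefficient $S^n$. Its right side and initial datum are
$$F^n-\widetilde F+(S-S^n)\widetilde Z,\qquad U_k^n-U_k+Z(0)-\widetilde Z(0).$$
In the derivative of the right side, $\dot{\widetilde Z}$ is multiplied only by $S-S^n=o(1)$. So for fixed $\theta$,
$$|Z^n-Z|(t)\le C\theta+o(1)+C\int_0^t|Z^n-Z|,$$
with $C$ independent of $\theta$. Apply Gronwall's lemma, let $n\to\infty$, and then let $\theta\to0$. This gives convergence in $C^kX$, and (14) gives convergence in $C^{k-1}Y$. ∎

## 4. Proof of Theorem A

### 4.1 The corner estimate

We use the classical Schauder estimate for conormal problems [15, Ch. 3]. Let $a$ be a uniformly positive $C^\alpha$ matrix. Suppose that $\varphi\in H^1$ satisfies
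$$\int a\nabla\varphi\cdot\nabla\xi=\int(G\cdot\nabla\xi+G_0\xi)\tag{15}$$
for all $\xi\in H^1$ supported near a point that is interior or lies on a $C^{1,\alpha}$ part of the boundary. Then, on a smaller neighbourhood,
$$\|\varphi\|_{C^{1,\alpha}}\le CM,\qquad M=\|G\|_{C^\alpha}+\|G_0\|_{L^\infty}+\|\varphi\|_{H^1}.$$

**Lemma 5.** *If (15) holds with $a=\mathrm{Id}$ for all $\xi\in H^1(\Omega)$, then $\|\varphi\|_{C^{1,\alpha}(\overline\Omega)}\le CM$.*

*Proof.* Only the corners need attention. Straighten a corner of angle $\omega$ by a $C^{1,\alpha}$ map whose derivative at the vertex is the identity. We obtain (15) on sectors $W_r$ of small radius $r$, with $a(0)=\mathrm{Id}$. Subtracting $G(0)\cdot q$ from $\varphi$, we may assume $G(0)=0$.

Put $m(r)=\|\nabla\varphi\|_{L^2(W_r)}$. Let $\psi$ minimize the Dirichlet integral on $W_r$ among functions equal to $\varphi$ on the circular arc. Its expansion in the functions $|q|^{j\pi/\omega}\cos(j\pi\theta/\omega)$ gives
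$$\|\nabla\psi\|_{L^2(W_{r/2})}\le2^{-\pi/\omega}\|\nabla\psi\|_{L^2(W_r)}\le2^{-\pi/\omega}m(r).$$
Testing (15) with $\varphi-\psi$ gives
$$\|\nabla(\varphi-\psi)\|_{L^2(W_r)}\le Cr^\alpha m(r)+CMr^{1+\alpha}.$$
Therefore
$$m(r/2)\le(2^{-\pi/\omega}+Cr^\alpha)m(r)+CMr^{1+\alpha}.$$
Since $\pi/\omega>1+\alpha$, iteration from a small fixed radius yields $m(r)\le CMr^{1+\alpha}$.

Now apply the classical estimate to $r^{-1-\alpha}\varphi(r\,\cdot)$, minus its mean, on a fixed annular sector. It gives $|\nabla\varphi|\le CMr^\alpha$ and $[\nabla\varphi]_{C^\alpha}\le CM$ on $\{r/4\le|q|\le r/2\}$. The second bound handles pairs of points whose radii differ by a factor of at most two. The first handles all other pairs. ∎

### 4.2 The Hessian

Let $Y^\flat\subset X^*$ be the Banach space of functionals
$$\ell(h,\xi)=c\,h(0)+\int_IG_1h_x+\int_\Omega(G\cdot\nabla\xi+G_0\xi),\qquad G_1,G\in C^\alpha,\quad G_0\in L^\infty,$$
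normed by the infimum over representations. Note that $\ell$ determines $c$ and $G_1$. Three kinds of functionals belong to $Y^\flat$.

**(a)** The functionals $h(1)$ and $\int_I\psi h$, for $\psi\in L^2$. Take $G_1=1$ and $G_1(x)=\int_x^1\psi$, respectively.

**(b)** The functional $\int_Iu\xi$, with norm at most $C_\delta\|u\|_{C^\alpha}$. Indeed, integration in $y$ gives
$$\int_Iu\xi=\int_\Omega\big(Eu\;\mu\cdot\nabla\xi+\delta^{-1}\chi'(y/\delta)\,u\,\xi\big).$$

**(c)** The functional $\int_\Omega(G\cdot\nabla Eh+G_0Eh)$, with norm at most
$$C\delta\|G\|_{C^\alpha}+C\big(\|G\|_{L^\infty}+\|G_0\|_{L^\infty}\big).$$
To see this, integrate in $y$. The coefficient of $h_x$ is $\int_{-\delta}^0\chi(y/\delta)\,G\cdot\nabla f\,dy$, and the terms containing $h$ are covered by (a).

By (a), (b) and $H^1(I)\subset C^\alpha(I)$, the operator $J$ maps $X$ boundedly to $Y^\flat$. So does the symmetric operator
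$$\langle\Lambda(u,\varphi),(h,\xi)\rangle=\lambda\int_Iuh+\int_I\varphi\int_I\xi.$$

Apart from its linear endpoint term, $\mathcal H$ is the sum of two integrals:

- over $\Omega$, of a smooth function of $(q,E\eta,\nabla E\eta,\nabla\phi)$;
- over $I$, of a smooth function of $(\gamma,\gamma',\eta,\eta_x)$.

These two functions do not depend on $\delta$. Composition with a smooth function is a smooth operation on $C^\alpha$. By (a) and (c), $\mathcal H'$ is therefore smooth into $Y^\flat$ on a ball about $U_*$ in $Y$. Likewise $\mathcal H''$ is smooth into the bounded symmetric forms on $X$, since its coefficients are smooth into $L^\infty$. Each derivative of these maps is bounded on the ball.

**Lemma 6.** *For $\delta$ small and then $\lambda$ large, $L=\mathcal H''(U_*)+\Lambda$ is coercive on $X$ and is an isomorphism $Y\to Y^\flat$.*

*Proof.* Write $Z=(u,\varphi)$ and $L=L_0+\mathcal R$, where
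$$\langle L_0Z,(h,\xi)\rangle=\sigma\int_I|\gamma'|^{-3}u_xh_x+\int_\Omega\nabla\varphi\cdot\nabla\xi+\langle\Lambda Z,(h,\xi)\rangle.$$
The remainder $\mathcal R$ is a sum of integrals with $C^\alpha$ coefficients independent of $\delta$. On $I$ they contain $uh$, $u_xh$ or $uh_x$. On $\Omega$ they pair one of $Eu,\nabla Eu,\nabla\varphi$ with one of $Eh,\nabla Eh,\nabla\xi$, but never $\nabla\varphi$ with $\nabla\xi$.

Below, $C$ is independent of $\delta$ and $\lambda$. The definition of $E$ gives
$$\|Eu\|_{H^1}^2\le C\delta\|u_x\|_{L^2}^2+C_\delta\|u\|_{L^2}^2,\qquad \|Eu\|_{C^{1,\alpha}}\le C\|u\|_{C^{1,\alpha}}+C_\delta\|u\|_{C^1}.$$
For small $\delta$, the first bound and Young's inequality give
$$|\langle\mathcal RZ,Z\rangle|\le\frac\sigma2\int_I|\gamma'|^{-3}u_x^2+\frac12\int_\Omega|\nabla\varphi|^2+C_\delta\|u\|_{L^2}^2.$$
By Poincaré's inequality, $L_s=L_0+s\mathcal R$ is then coercive for large $\lambda$, uniformly in $s\in[0,1]$.

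Let $Z\in Y$ and $\ell=L_sZ$. Testing with $(0,\xi)$ and applying Lemma 5 gives
$$\|\varphi\|_{C^{1,\alpha}}\le C\|\ell\|_{Y^\flat}+C\|u\|_{C^{1,\alpha}}+C_{\delta,\lambda}\|Z\|_{C^1}.$$
Testing with $(h,0)$, and comparing the coefficients $G_1$ by means of (a) and (c), gives
$$\|u\|_{C^{1,\alpha}}\le C\|\ell\|_{Y^\flat}+C\delta\|Z\|_Y+C_{\delta,\lambda}\|Z\|_{C^1}.$$
Fix $\delta$ small enough to absorb the term $C\delta\|Z\|_Y$ when these bounds are combined, and then fix $\lambda$.

Interpolate $C^1$ between $Y$ and $X$, and bound $\|Z\|_X$ by coercivity. This yields $\|Z\|_Y\le C_{\delta,\lambda}\|L_sZ\|_{Y^\flat}$, uniformly in $s$.

Finally, $L_0:Y\to Y^\flat$ is onto. Lax–Milgram gives a solution $Z\in X$, and $\Lambda Z\in Y^\flat$. Then Lemma 5 gives $\varphi\in C^{1,\alpha}$, and comparison of the coefficients $G_1$ gives $u_x\in C^\alpha$. The method of continuity finishes the proof. ∎

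### 4.3 Conclusion

Give $X$ the equivalent inner product $\langle L\cdot,\cdot\rangle$, and set
$$K=L^{-1}J,\qquad N=L^{-1}\mathcal H',\qquad S=L^{-1}\mathcal H'',\qquad Q=L^{-1}\Lambda.$$
The mapping properties in (A1)–(A3) were proved in §4.2. We also have
$$(KZ,Z)=\beta\big(u(0)^2+u(1)^2\big)\ge0.$$
If $JZ=0$, then $u=0$ and $\varphi|_\Gamma=0$, so $QZ=0$. Proposition 2 now proves Theorem A. ∎

**Remark.** Nontrivial compatible data exist at every angle. Take $g=0$ and a circular cap at rest on a flat bottom, with angle $\omega_s\in(0,\pi)$. The linearized compatibility map for $k=2$ is
$$(Z_0,Z_1,Z_2)\mapsto(KZ_1+SZ_0,\ KZ_2+SZ_1).$$
For large $s$, the operator $S+sK$ is injective, by Lemma 3 applied to $e^{st}Z$. It is then invertible on $X$ and $Y$ by the Fredholm alternative. If $Z_2-2sZ_1+s^2Z_0\in X$ is prescribed, the linearized system can be solved uniquely, first for $Z_1-sZ_0$ and then for $Z_0$. By the implicit function theorem, the nearby compatible jets are parametrized by a ball in $X$.

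## 5. Acute angles

Theorem B follows from Theorem A by elliptic regularity at fixed time. Assume that $\Gamma\in H^4$ has acute angles. Shrink $\mathcal O$ so that the angles stay uniformly acute, and fix a small $\vartheta\in(0,\alpha)$. We use the standard product, composition and trace rules in Sobolev spaces.

### 5.1 Two regularity rules and an identity

**(N)** *Let $2<s\le3+\vartheta$ and $\eta\in C^jH^s$. Consider a variational solution of a Neumann problem for the Laplacian in $\Omega_t$, pulled back to $\Omega$. If the right side is in $C^jH^{s-2}$, and the boundary data are in $C^jH^{s-3/2}$ on each side, then the gradient is in $C^jH^{s-1}$.*

We derive this from the classical polygon theorem [3; 5, Ch. 5]. On a convex polygon with largest angle $\omega$, and for $2\le r<1+\pi/\omega$, a variational Neumann solution with right side in $H^{r-2}$ and sidewise data in $H^{r-3/2}$ lies in $H^r$, with the corresponding estimate modulo constants.

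Our chart is now $C^{3,1/2}$, so $A\in C^jH^{s-1}$. Near a corner, straighten the sides, normalize the coefficient to $\mathrm{Id}$ at the vertex by a linear map, and dilate. The resulting opening is the contact angle. Since $s-1>1$, the dilated coefficient is arbitrarily close to $\mathrm{Id}$ in $H^{s-1}$ on a fixed acute triangle with this corner.

The space $H^{s-1}$ multiplies $H^{r-1}$ for $2\le r\le s$. A Neumann series therefore extends the polygon theorem to this coefficient. Apply it to cutoffs of the solution, gaining at most one derivative at a time. At other points use a smooth model domain. The pulled-back problems thus form a $C^j$ family of isomorphisms, modulo constants, onto the data satisfying the solvability condition. This proves (N), together with continuous dependence on $\eta$ and the data.

**(C)** *For a solution from Theorem A, if $\hat P|_\Gamma\in C^jH^r$ with $j<k$ and $0\le r\le2$, then $\eta\in C^jH^{r+2}$.*

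Indeed, (2b) reads $\eta_{xx}=a_0+a_1\hat P$, where $a_0,a_1$ are smooth functions of $(\gamma,\gamma',\gamma'',\eta,\eta_x)$. This first gives $\eta\in C^jH^2$, so $a_i\in C^jH^1$, which settles $r\le1$. For $r>1$ we then have $\eta\in C^jH^3$ and $a_i\in C^jH^2$, which settles the rest.

**The normal acceleration.** On the surface, the kinematic condition says that $\hat v=z_t+bz_x$, with $b=\hat v\cdot\nabla f(z)$. The material derivative there is $\partial_t+b\partial_x$. If $\hat v\in C^0H^2\cap C^1H^1$, we may take the normal trace of Euler's equation. This gives (5) and
$$-\partial_n(P+gq_2)=\big(z_{tt}+2bz_{tx}+b^2z_{xx}\big)\cdot n\quad\text{on }\Gamma_t,\tag{16}$$
where $z_{tt}=\eta_{tt}\mu+\eta_t^2(\mu\cdot\nabla)\mu$.

### 5.2 Proof of Theorem B

**From $(S_k)$ to Theorem A.** The following steps apply to a solution of class $(S_k)$. They also apply to data of class $k$, if "$\psi\in C^jH^s$" is read as "the initial derivatives of $\psi$ up to order $j$ lie in $H^s$".

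1. By (2a) and (N), $\hat v\in C^{k-2}H^2$.
2. By (1), $\phi\in C^{k-1}H^2$. Then (2a) gives $\eta_t\in C^{k-1}H^{1/2}$.
3. All terms of (16) other than $\eta_{tt}\,\mu\cdot n$ lie in $C^{k-2}H^1$. Hence $\eta\in C^kH^1$. In particular, the last compatibility condition is meaningful.
4. By (N), $\phi\in C^{k-1}H^{5/2}$. Hence $U\in C^{k-1}Y$.

For solutions, this reduces uniqueness to Theorem A.

For data, choose $\phi_k$ so that (2b) holds to order $k-1$. By (1), this prescribes a trace in $H^{1/2}(\Gamma)$, which we extend to $H^1(\Omega)$ by a fixed bounded operator. Differentiating (4) up to $k-1$ times shows that the resulting jet is compatible. The jet depends continuously on the data. So Theorem A applies, with $U_*$ the given initial state.

**From Theorem A to (6).** Let $U\in C^{k-1}Y\cap C^kX$ be the solution. Then $\hat v\in C^kL^2$, and the Neumann datum $\eta_t$ in (2a) lies in $C^{k-1}H^1$.

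1. By (1), $\hat P|_\Gamma\in C^{k-1}H^\vartheta$. Rules (C) and (N) give $\eta,\phi\in C^{k-1}H^{2+\vartheta}$.
2. By (1), $\hat P\in C^{k-1}H^1$. The same rules give $\eta,\phi\in C^{k-1}H^{5/2}$.
3. By (1), $\hat P\in C^{k-2}H^{3/2}$. The rules give $\eta,\phi\in C^{k-2}H^3$.
4. The Neumann problem (5), (16) now has right side in $C^{k-2}H^{1/2}$ and boundary data in $C^{k-2}H^1$. So $\hat P\in C^{k-2}H^{5/2}$. The rules give $\eta\in C^{k-2}H^4$ and $\phi\in C^{k-2}H^{3+\vartheta}$.
5. The right side of (5) now lies in $C^{k-2}H^1\cap C^{k-1}H^{1/2}$, and its bottom data lie in $C^{k-2}H^{3/2}\cap C^{k-1}H^1$. Rule (N) gives the assertion for $P_{v,v}$. If $k\ge3$, the data (16) lie in $C^{k-3}H^{3/2}$, so $\hat P\in C^{k-3}H^3$.

Every step is continuous in the indicated norms. Continuous dependence in (6) therefore follows from Theorem A. ∎

### 5.3 Comparison with the theorem of Ming and Wang

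The main theorem of [12] is Theorem 1.1, made precise as Theorem 6.1 (arXiv numbering). It is stated for $\mathfrak J=\nabla(P-P_{v,v})$. Its norm $\Sigma$ controls
$$\hat{\mathfrak J}\cdot n\in C^0H^1(\Gamma),\qquad \partial_t\hat{\mathfrak J}\in C^0L^2,\qquad \hat P_{v,v}\in C^0H^{5/2},$$
and the contact points in $C^1$. Its norm $\Sigma_h$ adds one time derivative of the first two quantities, bounded in time. Assuming the contact law to order three at $t=0$, the theorem gives a unique solution in $\Sigma_h$, depending continuously on the data in $\Sigma$. Finiteness of the higher norm at $t=0$ is implicit there: the conclusion requires it and the proof uses it.

Two conventions differ from ours. The iteration in [12] adds an auxiliary multiple of the graph function to the curvature. We omit this term, as the energies in [12] do. Also, [12] parametrizes the surface along transversal line segments, which corresponds to choosing $f$ with straight level lines.

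*Their hypotheses imply ours.* By Neumann regularity, $\mathfrak J\cdot n\in H^1$ puts the harmonic function $P-P_{v,v}$ in $H^{5/2}$. The time derivatives of $P_{v,v}$ are variational solutions in [12], so they lie in $H^1$. Thus $\Sigma$ gives $\hat P\in C^0H^{5/2}\cap C^1H^1$. Since $P=\sigma\kappa$ on the surface, this gives $(S_2)$. By (6) with $k=2$ we also have $\partial_t\hat P_{v,v}\in H^{5/2}$. The same reasoning, with one more time derivative, shows that their data with finite higher norm are of class $3$.

*Our conclusions imply theirs.* By (6),
$$\hat{\mathfrak J}\in C^{k-3}H^2\cap C^{k-2}H^{3/2}\cap C^{k-1}L^2.$$
Together with the rest of (6), this controls $\Sigma$ for $k=2$ and $\Sigma_h$ for $k=3$. It includes all space-time derivatives of $\mathfrak J$ of order $k-1$ in $L^2$, so the choice of regular interior coordinates is immaterial.

Theorem B with $k=3$ therefore contains their theorem, and adds continuity in time and in the data in the higher norm. The case $k=2$ gives well-posedness in the lower norm alone, with the contact law imposed only to order one.
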